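\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{qu}[thm]{Question}
\newtheorem{ntn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{disc}[thm]{Discussion}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ker}{Ker}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\fa{{\mathfrak a}}
\def\fm{{\mathfrak m}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\one{{\mathbf 1}}
\def\bs{{\mathbf s}}
\def\lra{\longrightarrow}

\begin{document}

\title[TIGHT CLOSURE AND FROBENIUS CLOSURE IN FAMILIES]{THE MEMBERSHIP LOCI OF TIGHT CLOSURE AND FROBENIUS CLOSURE IN FAMILIES}
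\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for families over an arbitrary finitely generated $\Z$-algebra, all the possible sets of fibres in which an element belongs to the tight closure, or to the Frobenius closure, of an ideal. Over $\Z$, the sets of primes that arise from Frobenius closure are exactly the recursively enumerable ones, and those that arise from tight closure are exactly their complements. This answers a question of Brenner and Katzman. The same construction shows that tight closure in characteristic zero depends on the choice of ground field and does not commute with localization, and that Frobenius test exponents admit no computable bound.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{\sc Introduction}

All rings in this paper are commutative, $p$ denotes a prime number, and $q$ denotes a power of $p$. Let $I$ be an ideal of a Noetherian ring $S$ of characteristic $p$, and let $I^{[q]}$ be the ideal generated by the $q$-th powers of its elements. An element $f$ lies in the {\em Frobenius closure\/} $I^F$ if $f^q\in I^{[q]}$ for some $q$. It lies in the {\em tight closure\/} $I^*$ if, for some $c$ outside all the minimal primes of $S$, we have $cf^q\in I^{[q]}$ for all large $q$. The same definitions apply to submodules of free modules, with powers taken entry by entry. The {\em Frobenius test exponent\/} $Q(I)$ is the least $q$ such that $(I^F)^{[q]}=I^{[q]}$.

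Both closures can be read off from the left module $\bigoplus_qS/I^{[q]}$ over the Frobenius skew polynomial ring. Left modules over that ring which are Artinian over $S$ have strong finiteness properties, such as the Hartshorne--Speiser--Lyubeznik Theorem; R.~Y. Sharp and Y. Yoshino \cite{SY} transferred these properties to right modules by Matlis duality. The purpose of such results is to make the two closures behave uniformly as the ideal varies. For example, M. Katzman and Sharp \cite{KS} bounded $Q(I)$ for all parameter ideals of a Cohen--Macaulay local ring. H. Brenner \cite{Br} showed that there need be no such bound for arbitrary ideals.

It is also important to know how the closures vary among the fibres of a family, because M. Hochster and C. Huneke \cite{HH99} define tight closure in characteristic zero in terms of such fibres. Here, too, the simplest kind of uniformity fails.

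\begin{thm}[H. Brenner and M. Katzman \cite{BK}]
In $\F_p[X,Y,Z]/(X^7+Y^7-Z^7)$, the element $X^3Y^3$ belongs to $(X^4,Y^4,Z^4)^*$ if $p\equiv3\pmod 7$, and does not if $p\equiv2\pmod 7$.
\end{thm}

Brenner and Katzman went on to ask \cite[Question 4.11]{BK} for a characterization of the sets $\{p : f\in (IS/pS)^*\}$, where $S$ is a finitely generated $\Z$-algebra. Later, Brenner and P. Monsky \cite{BM} found a one-parameter family in characteristic $2$ in which membership holds in the generic fibre and fails in almost all closed fibres. They deduced that tight closure does not commute with localization in that characteristic.

We shall answer the question of Brenner and Katzman over every base, and for both closures. Let $A$ be a finitely generated $\Z$-algebra, and let $\Spec^+A$ be the set of its primes of positive residue characteristic. A sequence $(\fa_j,b_j)_{j\in\N}$ of ideals and elements of $A$ is {\em computable\/} if some algorithm, given $j$, prints $b_j$ and generators of $\fa_j$ as integer polynomials in fixed generators of $A$. We call a subset of $\Spec^+A$ {\em enumerable\/} if it has the form
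$$
\Spec^+A\ \cap\ \bigcup_{j\in\N}\big(V(\fa_j)\setminus V(b_j)\big)
$$
for a computable sequence. A {\em family\/} over $A$ is a triple $(S,I,f)$ consisting of a finitely generated $A$-algebra, an ideal and an element. Its fibre at $\fp$ is written $(S(\fp),I(\fp),f(\fp))$. The following is proved as Theorem \ref{loci}.

\vspace{0.1in}
\noindent{\bf Theorem.} {\it For $\Sigma\subseteq\Spec^+A$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\Sigma$ is enumerable;
\item[(ii)] $\Sigma=\{\fp : f(\fp)\notin I(\fp)^*\}$ for some family over $A$;
\item[(iii)] $\Sigma=\{\fp : f(\fp)\in I(\fp)^F\}$ for some family over $A$.
\end{enumerate}}
\vspace{0.1in}

The families can be chosen so that only the ideal and the element move. For tight closure this follows from a more precise result (Theorem \ref{tight}), according to which a single tight closure relation can express any computable list of ordinary ideal membership relations. For a ring $T$ and an Abelian group $E$ we write $T_E=T\otimes_\Z E$.

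\vspace{0.1in}
\noindent{\bf Theorem.} {\it There is a finitely generated $\Z$-algebra $T$, whose geometric fibres are normal complete intersection domains of dimension $11$, with the following property. For every $A$ and every computable sequence $(\fa_j,b_j)$ in $A$, there are an ideal $I$ and an element $f$ of $T_A$ such that
$$
\big((IT_D)^*:_Df\big)=\bigcap_{j\in\N}(\fa_jD:_Db_j)
$$
for every $A$-algebra $D$ that is a regular domain essentially of finite type over a field of positive characteristic.}
\vspace{0.1in}

Hochster and Huneke attach a tight closure $I^{*K}$ to each field $K$ of characteristic zero contained in the ring, and they leave open whether these closures coincide \cite{HH99}. We shall deduce in Theorem \ref{zero} that $I^{*\Q}$ can be strictly smaller than $I^{*\C}$, and that localization fails in characteristic zero. We shall also see that $Q(I)$ has no computable bound (Corollary \ref{fte}).

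The proofs take place in a product of four copies of the cusp $XYZ=X^3+Y^3+Z^4$. In \S1 we describe the $q$-th roots of functions on the cusp as series invariant under a hyperbolic matrix. In \S2 that matrix is used to shift the tape of an automaton, and in \S3 the resulting equations are made linear over the ring. They are converted into closure relations in \S4.

\vspace{0.1in}
{\bf Note.} The description of cusps by invariant series, and their equations over $\C$, are classical; see \cite{Hi} and \cite{Ka}, and compare \cite{KT} for Frobenius lifts. We give the integral version that we need in full. The idea of storing a tape in the expanding coordinate of a piecewise affine map is taken from C. Moore \cite{Mo}, and that of turning such dynamics into linear equations from \L. Grabowski \cite{Gr}. Lemma \ref{post} is a standard form of E. Post's encoding of computations; see \cite{Po} and \cite{HHHL}.

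\section{\sc The Frobenius roots of a cusp}

\begin{ntn}
Let $\lambda=(5+\sqrt{21})/2$, so that $\lambda+\lambda^{-1}=5$. On $\R^2$ set $\varepsilon(x,y)=(\lambda x,\lambda^{-1}y)$ and $\nu(x,y)=x+y$. Put
$$
v_j=\frac{(3-j)(1,\lambda)+j(\lambda,1)}{3(1+\lambda)}\quad(0\le j\le3),\qquad \Lambda=\Z v_0+\Z v_1 .
$$
Then $\varepsilon v_0=v_3$ and $\varepsilon v_1=3v_3-v_2$, so that $\varepsilon\Lambda=\Lambda$. The lattice $\Lambda$ contains $(1,1)=v_0+v_3$ and is stable under interchange of $x$ and $y$.

Define $v_j$ for all $j\in\Z$ by $v_{j+3}=\varepsilon v_j$. The cones spanned by pairs of consecutive $v_j$ cover the open positive quadrant. In the basis $v_1-v_0,\,v_0$, the second coordinate is $\nu$, and $v_{-1},\ldots,v_4$ are
$$
(-1,2),\ (0,1),\ (1,1),\ (2,1),\ (3,1),\ (7,2);
$$
all the other $v_j$ have $\nu(v_j)\ge3$.

A {\em series\/} is a formal sum $z=\sum z(u)\chi^u$, over $u\in q^{-1}\Lambda$, whose support is bounded below in each coordinate. Its {\em order\/} $\nu(z)$ is the least value of $\nu$ on its support, and its {\em initial form\/} is the sum of its terms of that order. For $u$ in the open quadrant, put $\theta_u=\sum_{i\in\Z}\chi^{\varepsilon^iu}$. Finally, set
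$$
\Phi=XYZ-X^3-Y^3-Z^4 .
$$
\end{ntn}

\begin{prop}\label{cusp}
Let $B$ be the ring of $\varepsilon$-invariant series with integer coefficients and support in $\Lambda\cap[0,\infty)^2$. There is an isomorphism $\Z[[X,Y,Z]]/(\Phi)\cong B$, computable to any order, under which $\nu$ is the $(X,Y,Z)$-adic order and $X,Y,Z$ have initial forms $\chi^{v_1}$, $\chi^{v_2}$, $\chi^{v_0}+\chi^{v_3}$.
\end{prop}

\begin{proof}
No non-zero point of $\Lambda$ lies on an axis, since its orbit would accumulate at $0$. Each orbit in the open quadrant meets the cone spanned by $v_0$ and $v_3$, and $\nu$ attains its minimum on the orbit exactly there. For $n\ge1$, this cone has $3n+1$ lattice points with $\nu=n$, and only the two extreme ones share an orbit. So the associated graded ring of $B$ is free of rank $3n$ in degree $n$.

The three stated forms satisfy $\Phi_3:=XYZ-X^3-Y^3=0$. Modulo each prime, $\Phi_3$ is irreducible and the forms generate a ring of dimension two. Hence the map from $\Z[X,Y,Z]/(\Phi_3)$ to the associated graded ring is injective modulo each prime. The ranks agree, so it is an isomorphism. Therefore $\theta_{v_1},\theta_{v_2},\theta_{v_0}$ give a presentation $B\cong\Z[[X,Y,Z]]/(\Phi')$ in which $\Phi'$ has initial form $\Phi_3$.

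The only expression of $4v_0$ as a sum of three of the $v_j$ is $v_{-1}+v_0+v_1$. Thus $\chi^{4v_0}$ has coefficient $1$ in $\theta_{v_1}\theta_{v_2}\theta_{v_0}-\theta_{v_1}^3-\theta_{v_2}^3$, and so $Z^4$ has coefficient $-1$ in $\Phi'$.

The ideal generated over $\Z$ by $\Phi_3$ and its partial derivatives contains $XY$, $X^2Z$, $Y^2Z$, $XZ^2$, $YZ^2$, $X^4$ and $Y^4$. It therefore contains every monomial of degree $n\ge4$ except $Z^n$. By adding forms of degree $n-2$ to the variables, and multiplying by $1$ plus a form of degree $n-3$, we can remove these monomials from $\Phi'$ without changing its other terms of degree at most $n$. Doing this for $n=4,5,\ldots$ turns $\Phi'$ into $\Phi_3-Z^4\eta(Z)$ with $\eta(0)=1$. Now multiply by $\eta^3$ and take $\eta X,\eta Y,\eta Z$ as the variables.
\end{proof}

The next lemma will allow us to use series that are not invariant.

\begin{lem}\label{approx}
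Let $u=(x,y)\in q^{-1}\Lambda$ with $x,y>0$ and $xy\ge1$, and let $t\in\R$. Modulo series of order at least $t$ supported in $[0,\infty)^2$, the monomial $\chi^u$ is a finite sum $\sum\chi^ws_w$, where $w\in\Lambda\cap[0,\infty)^2$ and the $s_w$ are invariant integer series supported in $q^{-1}\Lambda\cap[0,\infty)^2$.
\end{lem}

\begin{proof}
Only finitely many such $u$ have $\nu(u)<t$, so we may use descending induction on $xy$. Write $u=av_j+bv_{j+1}$ with $a,b\ge0$. For a suitable $i$ we have $a+b=\nu(\varepsilon^iu)\ge2\sqrt{xy}\ge2$. Hence $u=w+u'$, where $w\in\{v_j,v_{j+1}\}$ and $u'\ne0$ lies in the same cone.

The slopes of $v_0,\ldots,v_3$ are $\lambda,\mu,\mu^{-1},\lambda^{-1}$, where $1<\mu=(2\lambda+1)/(\lambda+2)<2$. So the slopes of $w=(x_0,y_0)$ and $u'=(x',y')$ differ by a factor less than $\lambda$. For $i\neq0$, the product of the coordinates of $w+\varepsilon^iu'$ therefore exceeds $xy$, the difference being
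$$
(\lambda^i-1)(x'y_0-\lambda^{-i}x_0y')>0 .
$$
Now apply the inductive hypothesis to $\chi^u=\chi^w\theta_{u'}-\sum_{i\ne0}\chi^{w+\varepsilon^iu'}$.
\end{proof}

\begin{ntn}\label{four}
From now on we use four copies of the cusp. Let
$$
R=\Z[X_i,Y_i,Z_i : 1\le i\le4]\big/\big(\Phi(X_i,Y_i,Z_i) : 1\le i\le4\big),
$$
and let $\fm$ be the ideal generated by the twelve variables. Let $L=\Lambda^4$, on which $\Gamma=\langle\varepsilon\rangle^4$ acts. We write points of $\R^8$ as $(x,y)$ with $x,y\in\R^4$, so that $(x_i,y_i)$ belongs to the $i$-th factor. Let $\nu$ be the sum of all eight coordinates, and let $\one=(1,\ldots,1)\in L$.

Series are now indexed by $q^{-1}L$. For an Abelian group $E$, let $B_q(E)$ be the group of $\Gamma$-invariant series with coefficients in $E$ and support in $q^{-1}L\cap[0,\infty)^8$. By Proposition \ref{cusp}, $B_1(E)$ is the $\fm$-adic completion of $R_E$, and $\nu$ is the $\fm$-adic order. Put
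\begin{gather*}
h_0=X_1+Z_1,\qquad h_i=X_i+Y_i\ \ (1\le i\le4),\qquad h_{3+i}=X_i+Z_i-h_0\ \ (2\le i\le4),\\
h=h_1\cdots h_7,\qquad g=(X_1X_2X_3X_4)^4 .
\end{gather*}
Let $\pi:R\lra\Z[\tau]$ send $(X_i,Y_i,Z_i)$ to $(\tau,-\tau,0)$. Thus $\pi(h_0)=\tau$, $\pi(g)=\tau^{16}$, and $\pi(h_i)=0$ for $i\ge1$.
\end{ntn}

\begin{lem}\label{basic}
Let $K$ be a field.
\begin{enumerate}
\item[(i)] $R_K$ is a normal domain of dimension $8$, and $R_K[1/g]$ is smooth.
\item[(ii)] In $(R_K)_\fm$, the elements $h_0,\ldots,h_7$ form a regular sequence, and $\fm^{8n+1}\subseteq(h_0^n,\ldots,h_7^n)$ for all $n\in\N$.
\item[(iii)] If $s\in R_E$ has initial form $c\chi^u$, then $\pi(s)=\pm c\tau^{\nu(u)}+(\text{higher terms})$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The polynomial $\Phi=\Phi_3-Z^4$ is absolutely irreducible, being a sum of coprime forms of consecutive degrees. Since $X\Phi_X+Y\Phi_Y+Z\Phi_Z-3\Phi=-Z^4$, a singular point has $Z=XY=X^3+Y^3=0$, and so is the origin. Thus $R_K$ is the coordinate ring of a product of four geometrically normal, geometrically integral surfaces, each smooth away from the origin.

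(ii) Modulo $h_0,\ldots,h_7$, the associated graded ring is $K[X_1,\ldots,X_4]/(X_1^3,\ldots,X_4^3)$. It is therefore generated over $K[h_0,\ldots,h_7]$ in degrees at most $8$, and it vanishes modulo $h_0^n,\ldots,h_7^n$ in degrees above $8(n-1)+8$. Both claims follow, since $R_K$ is a complete intersection.

(iii) On initial forms, $\pi$ agrees with the homomorphism of the group ring of $L$ that sends $\chi^{v_j}$ to $(-1)^{j+1}\tau$, for $0\le j\le3$, in each factor.
\end{proof}

\section{\sc Automata and linear equations}

In \S\S2--4 we fix a finitely generated $\Z$-algebra $A$ and a computable sequence $(\fa_j,b_j)$. For an $A$-module $E$, put
$$
E_j=b_j\,(0:_E\fa_j).
$$
We shall construct one finite system of equations that detects all the $E_j$.

\begin{disc}\label{programs}
An {\em instruction\/} is a pair $(G,H)$ of $3\times3$ matrices over $A$. It allows a move from $G\zeta$ to $H\zeta$, for any $\zeta\in E^3$. We use the instructions whose moves are
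\begin{align*}
\text{choose:}&\quad(0,r_2,r_3)\to(r_1,r_2,r_3), &
\text{copy:}&\quad(r_1,r_2,r_3)\to(r_1,r_1,r_3),\\
\text{multiply:}&\quad(r_1,r_2,r_3)\to(r_1,ar_2,r_3), &
\text{add:}&\quad(r_1,r_2,r_3)\to(r_1,r_2,r_2+r_3),\\
\text{test:}&\quad(r_1,r_2,0)\to(r_1,r_2,0),
\end{align*}
where $a$ is $-1$ or one of the fixed generators of $A$. A {\em program\/} is a word in these finitely many instructions. By copying, multiplying and adding, a program can add any prescribed multiple of $r_1$ to $r_3$.

Let $\Pi_j$ be the following program: choose, add $-b_jr_1$ to $r_3$, and test; then, for each generator $a$ of $\fa_j$, add $ar_1$ to $r_3$ and test. It can be carried out from $(0,0,c)$ if and only if $c\in E_j$. The set $\{\Pi_j : j\in\N\}$ is recursively enumerable.
\end{disc}

\begin{lem}\label{post}
One can compute finite alphabets $\Delta,\Delta'$, homomorphisms $\varphi,\psi$ from words in $\Delta$ to words in $\Delta'$, words $\sigma_0,\sigma_1$ in $\Delta'$, and an assignment of instructions to some of the letters of $\Delta$, such that the programs spelled out by the solutions $\iota$ of
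\begin{equation}\label{pcp}
\varphi(\iota)\sigma_1=\sigma_0\psi(\iota)
\end{equation}
are exactly the $\Pi_j$.
\end{lem}

\begin{proof}
Take a non-deterministic Turing machine that writes an arbitrary program, one instruction at a time, and then searches for it among the $\Pi_j$. If it finds it, the machine erases its tape and stops. Describe the machine in the usual way by finitely many rewriting rules, each side of each rule containing exactly one state symbol. Let $c_0$ and $c_1$ be the initial and final configurations.

Let $\Delta'$ consist of the symbols used and a separator $\$$. For each rule, put a letter in $\Delta$ whose images under $\varphi$ and $\psi$ are the left and right sides of the rule. If the rule writes an instruction in the first phase, assign that instruction to the letter. For each symbol of $\Delta'$ that is not a state, put a letter in $\Delta$ which both maps send to that symbol. Let $\sigma_0=c_0\$$ and $\sigma_1=\$c_1$.

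Cut $\iota$ at its separators into blocks $\iota_1,\ldots,\iota_l$. Then (\ref{pcp}) says that $\varphi(\iota_1)=c_0$, $\varphi(\iota_{i+1})=\psi(\iota_i)$ and $\psi(\iota_l)=c_1$. Each configuration has one state symbol, so each block contains exactly one rule. The solutions thus correspond to the accepting computations.
\end{proof}

\begin{disc}\label{automata}
Number the letters of the disjoint union $\Delta\cup\Delta'\cup\{\vdash,\#,\dashv\}$ as $1,\ldots,m$. We define three automata with two tapes. Each is a finite directed graph with an initial vertex, a central vertex and a final vertex. Each edge reads a letter from one tape, or a letter from each tape.

The automaton $\mathcal G_0$ has an edge from the initial to the central vertex reading $(\vdash,\vdash)$, a loop at the central vertex reading $(a,a')$ for each pair of letters with $a\notin\{\vdash,\dashv\}$, and an edge from the central to the final vertex reading $(\dashv,\dashv)$. For an edge $e$ of $\mathcal G_0$, let $(G_e,H_e)$ be the instruction assigned to its first letter, or the pair of identity matrices if there is none.

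Write $[a;\sigma]$ for a path, with new interior vertices, that reads the word $\sigma$ letter by letter from tape 2 and then reads the letter $a$ from tape 1. The other two automata consist of the following paths.
$$
\begin{array}{c|ccc}
&\text{initial to central}&\text{central to central }(a\in\Delta)&\text{central to final}\\ \hline
\mathcal G_1&[{\vdash};{\vdash}]&[a;\varphi(a)]&[\#;\sigma_1\#]\\
\mathcal G_2&[{\vdash};{\vdash}\sigma_0]&[a;\psi(a)]&[\#;\#]
\end{array}
$$
A walk from the initial to the final vertex reads a pair of words of the form $({\vdash}\iota\#,\ {\vdash}\varphi(\iota)\sigma_1\#)$ in $\mathcal G_1$, and of the form $({\vdash}\iota\#,\ {\vdash}\sigma_0\psi(\iota)\#)$ in $\mathcal G_2$.

In all three automata, no edge enters the initial vertex. Moreover, any two edges that enter the same vertex read different letters from some tape that both of them read.
\end{disc}

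\begin{disc}\label{equations}
Fix a power $\rho$ of $\lambda$ with $\rho\ge100m$, and put
$$
t=4(m+1),\qquad t'=8(t+14)+1 .
$$
Encode a letter $a$ by the pair of digits $(a,m+1-a)$. The codes of different letters are incomparable in the componentwise order. Tape 1 uses the factors $i=1,2$ of $L$, and tape 2 uses the factors $i=3,4$. Thus an edge $e$ prescribes a digit $\delta_i$ for each factor belonging to a tape that it reads; we call these factors {\em active}.

Define affine maps $\alpha_e,\beta_e$ of $\R^8$ to be the identity on the inactive factors and to be
$$
\alpha_e(\xi,\eta)=(\delta_i+\rho^{-1}\xi,\ \delta_i+\rho\eta),\qquad
\beta_e(\xi,\eta)=(\delta_i+\rho\xi,\ \delta_i+\rho^{-1}\eta)
$$
on the active ones. They preserve $q^{-1}L$, and they act on series as operators of the form $\chi^w\gamma$ with $w\in L$ and $\gamma\in\Gamma$. On an active factor, $\beta_e\alpha_e^{-1}$ is given by
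\begin{equation}\label{step}
x_i\longmapsto\delta_i+\rho^2(x_i-\delta_i),\qquad y_i\longmapsto\delta_i+\rho^{-2}(y_i-\delta_i).
\end{equation}

We introduce an unknown series $z_0$, and an unknown series $z_e$ for each edge, all with coefficients in $E$. At each non-final vertex $o$ of each automaton we impose the equation
\begin{equation}\label{flow}
[z_0]+\sum_{e\text{ into }o}\beta_ez_e=\sum_{e\text{ out of }o}\alpha_ez_e ,
\end{equation}
where the bracketed term is present only when $o$ is initial. For $\mathcal G_0$ we also introduce unknowns $z'_e$ with coefficients in $E^3$, and impose
\begin{equation}\label{registers}
[(0,0,z_0)]+\sum_{e\text{ into }o}H_e\beta_ez'_e=\sum_{e\text{ out of }o}G_e\alpha_ez'_e .
\end{equation}
Finally, we impose the {\em mirror images\/} of all these equations. They are obtained by interchanging $x$ and $y$ in the maps $\alpha_e,\beta_e$; they involve the same $z_0$, but new copies of the other unknowns. Call the resulting finite system $\mathcal E$.
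\end{disc}

\begin{prop}\label{machine}
\begin{enumerate}
\item[(i)] Suppose that series supported in $q^{-1}L\cap[-2,\infty)^8$ satisfy $\mathcal E$ modulo terms of order at least $t'$. Then each coefficient $z_0(u)$ with $\nu(u)\le t$ belongs to some $E_j$.
\item[(ii)] Given $j$ and $p$, there are a power $q_0$ of $p$ and $u\in q_0^{-1}L$, with $\nu(u)<t$, having the following property. For every $E$ and every $c\in E_j$, the system $\mathcal E$ has an exact solution, by finite sums supported in $q_0^{-1}L\cap[-1,\infty)^8$, in which $z_0=c\chi^u$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $u=(x,y)$ and $c=z_0(u)\ne0$. One of $\sum x_i$ and $\sum y_i$ is at most $t/2$. Because of the mirror equations, we may assume that $\sum x_i\le t/2$. All coordinates of $u$ lie in $J=[-2,t+14]$.

In any one of the automata, define a {\em run\/} as follows. Start at the initial vertex with the point $u$. From a vertex and a point $u'$, follow an outgoing edge $e$ such that $(\alpha_ez_e)(u')\ne0$, and replace $u'$ by $u''=\beta_e\alpha_e^{-1}u'$. Then $(\beta_ez_e)(u'')\ne0$. By (\ref{step}), the $y$-coordinates remain in $J$ throughout.

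Since the unknowns are supported in $[-2,\infty)^8$, we have, on the active factors,
\begin{equation}\label{support}
x_i\ge\delta_i-2/\rho\ \text{ on the support of }\alpha_ez_e,\qquad
y_i\ge\delta_i-2/\rho\ \text{ on the support of }\beta_ez_e .
\end{equation}
The same holds for $z'_e$. After a step along $e$, each active $y_i$ is within $1/4$ of $\delta_i$. Any other edge into the new vertex has a larger digit on one of these factors, and so, by (\ref{support}), its incoming terms vanish at $u''$. It follows from (\ref{flow}) that a run can be continued whenever its vertex is not final and its point has $\nu<t'$.

Consider first $\mathcal G_0$. Here all four factors are active and $\sum\delta_i=t/2$, so (\ref{step}) preserves the inequality $\sum x_i\le t/2$. Hence $\nu<t'$ throughout. Together with (\ref{support}), this inequality also shows that, whenever an edge is about to be followed,
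\begin{equation}\label{close}
|x_i-\delta_i|\le6/\rho\qquad(1\le i\le4).
\end{equation}
The points at non-final vertices therefore lie in a bounded, and so finite, subset of $q^{-1}L$. No pair consisting of a vertex and a point can recur, since it determines the preceding pair and no edge enters the initial vertex. So the run reaches the final vertex. Let $a_1\cdots a_l$ and $a'_1\cdots a'_l$ be the words that it reads; both end in $\dashv$.

Now consider $\mathcal G_1$ or $\mathcal G_2$. The $x$-coordinates of a tape depend only on the letters already read from that tape. Suppose that a run has read $a_1\cdots a_i$ and $a'_1\cdots a'_{i'}$, with $i,i'<l$. By (\ref{close}), its $x$-coordinates are within $6/\rho$ of the codes of $a_{i+1}$ and $a'_{i'+1}$. So $\nu<t'$, and the run can be continued unless its vertex is final. By (\ref{support}) and the incomparability of codes, the next letter read is $a_{i+1}$ or $a'_{i'+1}$, according to the tape. No edge of these automata reads $\dashv$, so that $i,i'$ stay below $l$. Hence both runs reach their final vertices. On comparing the two tapes up to their first $\#$, we see that $a_1\cdots a_l$ begins with ${\vdash}\iota\#$ for a solution $\iota$ of (\ref{pcp}).

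Return to the run in $\mathcal G_0$, with edges $e_1,\ldots,e_l$ and points $u_0=u,u_1,\ldots,u_l$. At $u_i$, for $i<l$, the only incoming edge that can contribute to (\ref{registers}) is $e_i$. By (\ref{support}) and (\ref{close}), the only outgoing edge that can contribute is $e_{i+1}$. With $\zeta_i=z'_{e_i}(\alpha_{e_i}^{-1}u_{i-1})$, we obtain
$$
(0,0,c)=G_{e_1}\zeta_1,\qquad H_{e_i}\zeta_i=G_{e_{i+1}}\zeta_{i+1}\quad(1\le i<l).
$$
Thus the program $\Pi_j$ spelled out by $\iota$ can be carried out from $(0,0,c)$, and $c\in E_j$.

(ii) Let $\iota$ be a solution of (\ref{pcp}) that spells out $\Pi_j$. Pad ${\vdash}\iota\#$ and ${\vdash}\varphi(\iota)\sigma_1\#$ to equal length with further letters $\#$, and append $\dashv$ to both. Then $\mathcal G_0$ has a walk from its initial to its final vertex reading these two words, and $\mathcal G_1,\mathcal G_2$ have such walks reading initial segments of them.

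Start with a point of $(0,1)^4$ and apply the inverses of the $x$-maps in (\ref{step}), going backwards along the walk in $\mathcal G_0$. These inverses preserve $[0,m]^4$ and the inequality $\sum x_i<t/2$. The resulting points $x$ fill an open set, so we may take $x\in\Z[1/p]^4$. Then $u=(x,x)$ lies in some $q_0^{-1}L$, and $\nu(u)<t$.

Move $u$ along each of the three walks by (\ref{step}). All coordinates stay in $[0,m]$. If $e$ takes $u'=(x',y')$ to $(x'',y'')$, then the active coordinates of $\alpha_e^{-1}u'$ are $(x''_i-\delta_i)/\rho$ and $(y'_i-\delta_i)/\rho$, and these are at least $-1$. Let $z_e$ be the sum of the terms $c\chi^{\alpha_e^{-1}u'}$ over all uses of $e$. Then (\ref{flow}) holds term by term. Define $z'_e$ in the same way, with $c$ replaced by the successive vectors $\zeta$ in an execution of $\Pi_j$ from $(0,0,c)$; then (\ref{registers}) holds. Since $u$ is symmetric, the mirror images of these series solve the mirror equations.
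\end{proof}

\section{\sc Linear equations over the cusp}

We now replace $\mathcal E$ by a matrix over $R_A$. For a matrix $M$ over a ring of characteristic $p$, we write $M^{[q]}$ for the matrix of $q$-th powers of its entries.

\begin{prop}\label{transfer}
One can compute integers $0<k<n$, a matrix $M$ over $R_A$ with (say) $r$ columns, and a row vector $\ell\in R_A^r$, with the following properties. Put $\fq=(h_0^n,\ldots,h_7^n)+\fm^{8n+1}$. For an $A$-algebra $D$ of characteristic $p$ and a $D$-module $E$, put
$$
N_q(E)=\big\{\ell^{[q]}\bs : \bs\in R_E^r,\ M^{[q]}\bs\equiv0\bmod\fq^{[q]}R_E\big\},\qquad
E_{j,q}=b_j^q\,(0:_E\fa_j^{[q]}).
$$
\begin{enumerate}
\item[(i)] If $d\in D$ annihilates $E_{j,q}$ for all $j$, then $dN_q(E)\subseteq\fm^{kq+1}R_E$.
\item[(ii)] Given $j$ and $p$, there is $\kappa<k$ such that, for all large $q$, all $E$ and all $c\in E_{j,q}$, some $\eta\in N_q(E)$ satisfies $\pi(\eta)=\pm c\tau^{\kappa q}+(\text{higher terms})$.
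\end{enumerate}
\end{prop}

\begin{proof}
Write $\mathcal E$ as $\sum_\mu\Xi_{i\mu}z_\mu=0$ in scalar unknowns $z_\mu$, one of which is $z_0$. Each $\Xi_{i\mu}$ is an $A$-linear combination of operators $\chi^w\gamma$, and so commutes with multiplication by invariant series. Choose an integer $C\ge2$ such that each $\Xi_{i\mu}$ takes series supported in $[-2,\infty)^8$ to series supported in $[-C,\infty)^8$. Choose an integer $N$ with $11(N-C)\ge8N+t'$, and put
$$
k=8N+t,\qquad n=8N+t' .
$$

For $z$ supported in $[-C,\infty)^8$, define the invariant series
$$
\Tr z=\sum_{\gamma\in\Gamma}\gamma(\chi^{N\one}z).
$$
The term indexed by $\gamma$ has order at least $(N-C)\nu(\gamma\one)$, so the sum converges. Since $\nu(\gamma\one)\ge11$ for $\gamma\ne1$,
\begin{equation}\label{low}
\Tr z\equiv\chi^{N\one}z\quad\text{modulo terms of order at least }n .
\end{equation}
We also have
\begin{equation}\label{high}
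\nu(z)\ge8(4n+1)^2\quad\Longrightarrow\quad\nu(\Tr z)>8n .
\end{equation}
Indeed, every point in the support of $\chi^{N\one}z$ then has all coordinates at least $1$ and one coordinate at least $(4n+1)^2$. So some product $x_iy_i$ is at least $(4n+1)^2$, and this product is $\Gamma$-invariant.

Choose $t''$ so that $z$ and all the $\Xi_{i\mu}z$ have order at least $8(4n+1)^2$ whenever $z$ is supported in $[-2,\infty)^8$ and $\nu(z)\ge t''$. Let $\Omega$ be the finite set of $w\in L\cap[-2,\infty)^8$ with $\nu(w)<t''$. Index the columns by the pairs $(\mu,w)$ with $w\in\Omega$, and choose entries in $R_A$ such that, modulo $\fm^{8n+1}$,
$$
M_{i,(\mu,w)}\equiv\Tr(\Xi_{i\mu}\chi^w),\qquad \ell_{(0,w)}\equiv\Tr(\chi^w),\qquad \ell_{(\mu,w)}=0\quad(\mu\ne0).
$$
All these choices are effective.

Fix $q$, and let $A$ act on $E$ through the $q$-th power of the structure map. The modules $E_j$ of \S2 then become the $E_{j,q}$. The rescaling $c\chi^u\mapsto c\chi^{qu}$ identifies $B_q(E)$ with the completion of $R_E$. It multiplies orders by $q$ and turns the actions of $M$ and $\ell$ into those of $M^{[q]}$ and $\ell^{[q]}$. For $\bs=(s_{\mu w})\in B_q(E)^r$, set $z_\mu=\sum_{w\in\Omega}\chi^ws_{\mu w}$. Modulo terms of order greater than $8n$,
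\begin{equation}\label{dictionary}
(M\bs)_i\equiv\Tr\Big(\sum_\mu\Xi_{i\mu}z_\mu\Big),\qquad \ell\bs\equiv\Tr z_0 .
\end{equation}
By Lemma \ref{basic}(ii), we have $\fm^{8nq+1}\subseteq\fq^{[q]}\subseteq\fm^{nq}$ in characteristic $p$.

(i) Take $\bs$ as in the definition of $N_q(E)$, and regard it as a vector over $B_q(E)$. Then $M\bs$ has order at least $n$. By (\ref{low}) and (\ref{dictionary}), the $z_\mu$ satisfy $\mathcal E$ modulo terms of order at least $t'$. Proposition \ref{machine}(i) gives $\nu(dz_0)>t$, and so $\nu(d\,\ell\bs)>k$.

(ii) Take the solution in Proposition \ref{machine}(ii), and let $q\ge q_0$. For each monomial $\chi^{u'}$ occurring in it, Lemma \ref{approx} applies to all four factors of $\chi^{u'+2\cdot\one}$. So there is $\bs\in B_q(E)^r$ whose associated series $z_\mu$ differ from this solution by series of order at least $t''$ supported in $[-2,\infty)^8$. By (\ref{low}), (\ref{high}) and (\ref{dictionary}), $M\bs$ has order greater than $8n$, and $\ell\bs\equiv c\chi^{u+N\one}$ modulo terms of order at least $n$. Rescale, and approximate $\bs$ modulo $\fm^{8nq+1}$ by a vector over $R_E$. Lemma \ref{basic}(iii) now gives the claim, with $\kappa=8N+\nu(u)$.
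\end{proof}

\section{\sc Tight closure and Frobenius closure}

We keep the notation of Proposition \ref{transfer}.

\begin{rmk}\label{facts}
We shall use three results of Hochster and Huneke. Let $S$ be essentially of finite type over a field of characteristic $p$.
\begin{enumerate}
\item[(i)] If $S$ is a domain, $c\ne0$ and $S[1/c]$ is regular, then some power $c^i$ is a {\em test element\/}: whenever $\xi$ lies in the tight closure of a submodule $\mathcal N\subseteq S^r$, we have $c^i\xi^{[q]}\in\mathcal N^{[q]}$ for all $q$ \cite[Theorem 6.1]{HH94}.
\item[(ii)] Tight closure persists under homomorphisms from $S$ to Noetherian rings \cite[Theorems 6.23 and 6.24]{HH94}.
\item[(iii)] If $S$ is a finitely generated domain over an algebraically closed field, then the non-zero elements of its Jacobian ideal are test elements \cite[Corollary 1.5.5]{HH99}.
\end{enumerate}
\end{rmk}

\begin{lem}\label{ideals}
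Let $S$ be a Noetherian domain of characteristic $p$, let $\mathcal N\subseteq S^r$ be a submodule, and let $\xi\in S^r$. Identify $S^r$ with the forms of degree $r-1$ in $S[U,V]$. Let $f$ be the form corresponding to $\xi$, and let $I=(\mathcal N)+(U,V)^r$. Then $f\in I^*$ if and only if $\xi\in\mathcal N^*$, and $f\in I^F$ if and only if $\xi\in\mathcal N^F$.
\end{lem}

\begin{proof}
The ring $S[U,V]$ is free over $S[U^q,V^q]$. So, for $c\in S[U,V]$ of degree less than $q$, we have $cf^q\in I^{[q]}$ if and only if $c'f^q\in I^{[q]}$ for every coefficient $c'$ of $c$. The latter condition can be tested in degree $(r-1)q$ of $S[U^q,V^q]$, where it says that $c'\xi^{[q]}\in\mathcal N^{[q]}$.
\end{proof}

\begin{ntn}
Put $\Psi=W_2^2-hW_1W_2-W_1^3-h^7$, and
\begin{align*}
S&=R[W_0,W_1]/(W_1^2-hW_1-gW_0), & T&=S[U,V],\\
S'&=R[W_1,W_2]/(\Psi), & T'&=S'[U,V].
\end{align*}
These rings are free over $R$. They depend neither on $A$ nor on the sequence $(\fa_j,b_j)$.
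\end{ntn}

\begin{lem}
For every field $K$, the rings $T_K$ and $T'_K$ are normal complete intersection domains of dimension $11$.
\end{lem}

\begin{proof}
Both $S_K$ and $S'_K$ are complete intersections of dimension $9$, flat over the normal domain $R_K$. The ring $S_K[1/g]=R_K[1/g][W_1]$ is a domain, and hence so is $S_K$. Moreover $S_K$ is smooth over $R_K$ outside $V(g,h)$. This set has codimension two, since $h$ is non-zero in each of the domains $R_K/(X_i)$. So $S_K$ is normal.

The fibres of $S'_K$ over $R_K$ are Weierstrass cubics, and so are integral. The generic fibre is smooth, its discriminant being $-h^{13}(1+432h)$. Hence $S'_K$ is a domain that is regular in codimension one, and so it is normal.
\end{proof}

The next theorem is the central result of the paper.

\begin{thm}\label{tight}
One can compute an ideal $I$ and an element $f$ of $T_A$ with the following property. Let $D$ be an $A$-algebra that is a regular domain essentially of finite type over a field of characteristic $p$, and let $d\in D$. Then
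$$
df\in(IT_D)^*\quad\Longleftrightarrow\quad db_j\in\fa_jD\ \text{ for all }j .
$$
\end{thm}

\begin{proof}
Let $\mathcal M\subseteq R_A^r$ be generated by $\fq R_A^r$ and the rows of $M$. Put $\mathcal N=\mathcal MS_A$ and
$$
\xi=W_1\,h_0^{n-k}h^{n-1}\,\ell\in S_A^r .
$$
Define $I$ and $f$ from $\mathcal N$ and $\xi$ as in Lemma \ref{ideals}. We keep the same letters after base change to $D$. The ring $S_D$ is a domain, and we must determine when $d\xi\in\mathcal N^*$. By Lemma \ref{basic}(ii), the ring $\overline R=R_{\F_p}/\fq^{[q]}$ is the Artinian Gorenstein ring $(R_{\F_p})_\fm/(h_0^{nq},\ldots,h_7^{nq})$.

Suppose first that $db_j\in\fa_jD$ for all $j$. Take $E=\operatorname{Hom}_{\F_p}(D,\F_p)$. Then $d^q$ annihilates every $E_{j,q}$, so that Proposition \ref{transfer}(i) gives
\begin{equation}\label{kill}
\fm^{(8n-k)q}d^qN_q(E)\subseteq\fm^{8nq+1}R_E\subseteq\fq^{[q]}R_E .
\end{equation}
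Since $\overline R$ is Gorenstein, the module $\overline R\otimes E$ is the $\F_p$-dual of $\overline R\otimes D$. Hence a row vector over $\overline R\otimes D$ lies in the row space of $M^{[q]}$ if it annihilates every $\bs\in(\overline R\otimes E)^r$ with $M^{[q]}\bs=0$. So (\ref{kill}) yields
$$
\fm^{(8n-k)q}d^q\ell^{[q]}\subseteq\mathcal M^{[q]} .
$$
As $h\in\fm^7$ and $g\in\fm^{14}$, the equation of $W_1$ shows by induction that $W_1^i\in\fm^{7(i-1)}S$ for $i\ge1$. Therefore $h\,(W_1h_0^{n-k}h^{n-1})^q\in\fm^{(8n-k)q}S$. Thus $h\,(d\xi)^{[q]}\in\mathcal N^{[q]}$ for all $q$, and $d\xi\in\mathcal N^*$.

Conversely, suppose that $d\xi\in\mathcal N^*$. The ring $S_D[1/g]$ is smooth over $D$, and so regular. By Remark \ref{facts}(i), there is $i$ such that $g^i(d\xi)^{[q]}\in\mathcal N^{[q]}$ for all $q$. Setting $W_0=0$ and taking the coefficient of $W_1$ defines an $R_D$-linear map $S_D\lra R_D$ which sends $W_1^q$ to $h^{q-1}$. Hence
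$$
g^id^qh_0^{(n-k)q}h^{nq-1}\ell^{[q]}\in\mathcal M^{[q]} .
$$
Fix $j$. For large $q$, take $E=D/\fa_j^{[q]}D$ and $c=b_j^q\in E_{j,q}$, and let $\eta$ be as in Proposition \ref{transfer}(ii). Then $h_0^{(n-k)q}h^{nq-1}$ annihilates $g^id^q\eta$ in $\overline R\otimes E$. Since $h_0,\ldots,h_7$ is a regular sequence,
$$
g^id^q\eta\in(h_0^{kq},h_1,\ldots,h_7)R_E+\fq^{[q]}R_E .
$$
On applying $\pi$ we obtain
$$
\pm d^qc\,\tau^{16i+\kappa q}+(\text{higher terms})\in\tau^{kq}E[\tau].
$$
For large $q$ we have $16i+\kappa q<kq$, and so $(db_j)^q\in\fa_j^{[q]}D$. The Frobenius homomorphism of the regular ring $D$ is faithfully flat. Therefore $db_j\in\fa_jD$.
\end{proof}

\begin{thm}\label{frob}
One can compute an ideal $I'$ and an element $f'$ of $T'_A$ such that, for every $A$-algebra $K$ that is a field of characteristic $p$,
$$
f'\in(I'T'_K)^F\quad\Longleftrightarrow\quad b_j\notin\fa_jK\ \text{ for some }j .
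$$
\end{thm}

\begin{proof}
Put $\mathfrak h=(h_1,\ldots,h_7)$ and $g'=\prod_{i=1}^4(X_i^2+Z_i^3)$. The kernel of $\pi$ on $R_K$ is $P=\mathfrak h+(Z_1,\ldots,Z_4)$. Since $\Phi(X,-X,Z)=-Z(X^2+Z^3)$, we have $g'P\subseteq\mathfrak h$; also $g'\notin P$. So $h_1,\ldots,h_7$ is a regular system of parameters of $(R_K)_P$. Extend $\pi$ to $S'_K$ by sending $W_1,W_2$ to $0$. We claim that, in $S'_K$,
\begin{equation}\label{sandwich}
\mathfrak h\ \subseteq\ \big((\mathfrak h,W_1)^{[q]}:W_2^q\big)\ \subseteq\ \Ker\pi .
\end{equation}

Give $h,W_1,W_2$ the weights $1,2,3$. Use of $\Psi$ to eliminate $W_2^2$ never lowers weights. So $W_2^q$ is a combination of monomials $h^aW_1^bW_2^c$ with $c\le1$ and $a+2b+3c\ge3q$. Hence $W_2^q\in(h^{q-1},W_1^q)$, and the first inclusion follows.

If the second inclusion failed, then $W_2^q$ would belong to $(\mathfrak h,W_1)^{[q]}+(\Psi)$ in the regular local ring of $R_K[W_1,W_2]$ at $(P,W_1,W_2)$. This would give
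$$
\Psi^{q-1}W_2^q\in(h_1^q,\ldots,h_7^q,W_1^q,W_2^{2q}).
$$
The left-hand side is a polynomial over $\F_p$ in the regular parameters $h_1,\ldots,h_7,W_1,W_2$. Since $\frac12+\frac13+\frac17\ne1$, the monomial $(hW_1W_2)^{q-1}$ arises in the expansion of $\Psi^{q-1}$ in only one way, and has coefficient $\pm1$. This is a contradiction, and (\ref{sandwich}) is proved.

Append the row $g'W_2\ell$ to $M$. Let $\mathcal N'$ be the submodule of a free $S'_A$-module generated by the columns of the resulting matrix, by $\fq$ in each of the old coordinates, and by $(\mathfrak h,W_1,g'W_2h_0^n)$ in the new coordinate. Let $\xi'$ have entry $g'W_2h_0^k$ in the new coordinate and zeros elsewhere. Define $I'$ and $f'$ as in Lemma \ref{ideals}. Over $K$, we have $\xi'^{[q]}\in\mathcal N'^{[q]}$ if and only if there are $\bs\in(S'_K)^r$ and $s'\in S'_K$ with
\begin{equation}\label{condition}
M^{[q]}\bs\equiv0\bmod\fq^{[q]},\qquad
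(g'W_2)^q\big(\ell^{[q]}\bs+h_0^{nq}s'-h_0^{kq}\big)\in(\mathfrak h,W_1)^{[q]} .
\end{equation}

Suppose that $b_j\notin\fa_jK$. For $E=K$ we then have $E_{j,q}=K$. By Proposition \ref{transfer}(ii), the ideal $\pi(N_q(K))+(\tau^{nq})$ of $K[\tau]$ contains $\tau^{kq}$ for large $q$. So we can choose $\bs$ and $s'$ over $R_K$ which satisfy the first condition in (\ref{condition}) and for which $\ell^{[q]}\bs+h_0^{nq}s'-h_0^{kq}\in P$. The second condition follows from $g'P\subseteq\mathfrak h$ and (\ref{sandwich}).

Suppose instead that $b_j\in\fa_jK$ for all $j$, and that (\ref{condition}) holds. By (\ref{sandwich}), we have $\pi(\ell^{[q]}\bs+h_0^{nq}s')=\tau^{kq}$. However, $S'_K$ is free over $R_K$, so Proposition \ref{transfer}(i), with $d=1$, gives $\ell^{[q]}\bs\in\fm^{kq+1}S'_K$. As $n>k$, this is a contradiction.
\end{proof}

\section{\sc Membership loci and further applications}

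\begin{thm}\label{loci}
Let $A$ be a finitely generated $\Z$-algebra, and let $\Sigma\subseteq\Spec^+A$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\Sigma$ is enumerable;
\item[(ii)] $\Sigma=\{\fp : f(\fp)\notin I(\fp)^*\}$ for some family over $A$;
\item[(iii)] $\Sigma=\{\fp : f(\fp)\in I(\fp)^F\}$ for some family over $A$.
\end{enumerate}
The ring of the family can be taken to be $T_A$ in {\rm (ii)} and $T'_A$ in {\rm (iii)}.
\end{thm}

\begin{proof}
Let $K$ be the residue field at $\fp$. Then $b_j\notin\fa_jK$ if and only if $\fp\in V(\fa_j)\setminus V(b_j)$. So Theorems \ref{tight} and \ref{frob} show that (i) implies (ii) and (iii).

For the converses we use the classical computable degree bounds for polynomial ideals \cite{Se} (see also \cite{DS}). They show that ideal membership, primality and dimension, for ideals with a bounded number of generators of bounded degrees over an algebraically closed field, are expressed by first-order formulae in the coefficients, and that these formulae can be computed. By effective elimination of quantifiers, a first-order condition on the images in $\overline K$ of the generators of $A$ defines a computable constructible subset of $\Spec A$.

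Let $(C,I,f)$ be a family over $A$. For fixed $p$ and $q$, the requirement that $K$ have characteristic $p$ and $f(\fp)^q\in I(\fp)^{[q]}$ is such a condition. The union over all $p$ and $q$ is enumerable, so (iii) implies (i).

Put $\overline C=C\otimes_A\overline K$. We have $f(\fp)\in I(\fp)^*$ if and only if $f\in(I\overline C)^*$. One direction is persistence. For the other, a multiplier in $\overline C$ is defined over a finite extension of $K$. Its norm is a multiple of it which lies in $C(\fp)$ and avoids the minimal primes, and faithful flatness applies.

Tight closure can be tested modulo the minimal primes. So, by Remark \ref{facts}(ii) and (iii), $f\notin(I\overline C)^*$ if and only if there are a prime $P$ of $\overline C$ and a power $q$ such that
$$
J_Pf^q\not\subseteq I^{[q]}(\overline C/P),
$$
where $J_P$ is the Jacobian ideal of $\overline C/P$. For fixed $p$ and $q$, and a fixed bound on the number and degrees of the generators of $P$, this is a first-order condition. The union over all these data is enumerable, so (ii) implies (i).
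\end{proof}

For $A=\Z$, the enumerable sets are just the recursively enumerable sets of primes. We obtain the answer to \cite[Question 4.11]{BK}.

\begin{cor}\label{primes}
A set of primes has the form $\{p : f(p)\in I(p)^*\}$, for a family over $\Z$, if and only if its complement is recursively enumerable. It has the form $\{p : f(p)\in I(p)^F\}$ if and only if it is itself recursively enumerable. \qed
\end{cor}

Thus these sets need not be described by congruences, and need not have a density. For instance, there is a tight closure relation that holds exactly at the Mersenne primes. Taking $A=\F_p[a]$ in Theorem \ref{loci} describes, in the same way, all the possible behaviours of one-parameter families such as that of \cite{BM}.

\begin{disc}
We recall the definitions of \cite[Chapters 2 and 3]{HH99}. Let $C$ be a finitely generated algebra over a field $K$ of characteristic zero. Then $f\in I^{*K}$ if $(C,I,f)$ descends to a family over a finitely generated $\Z$-subalgebra $A\subseteq K$ in which $f(\fp)\in I(\fp)^*$ for all closed points $\fp$ of a dense open subset of $\Spec A$. For $K=\Q$, this means that membership holds modulo all but finitely many primes, in any model over $\Z$.

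Such a ring $C$ also has a $\Q$-tight closure, often called the {\em equational\/} tight closure: $f\in I^{*\Q}$ if $f\in(I\cap C_0)^{*\Q}$ for some finitely generated $\Q$-subalgebra $C_0$ containing $f$. One always has $I^{*\Q}\subseteq I^{*K}$.
\end{disc}

\begin{thm}\label{zero}
\begin{enumerate}
\item[(i)] The normal domain $T_\C$ has an ideal $J$ with $J^{*\Q}\ne J^{*\C}$.
\item[(ii)] The normal domain $C=T_\Q[a]$, where $a$ is an indeterminate, has an ideal $J$ with $J^{*\Q}\,C[1/a]\ne(JC[1/a])^{*\Q}$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Let $A=\Z[a]\subseteq\C$, with $a$ transcendental. Let $b_j$ run through all the elements of $A$, and put $\fa_j=(b_j^2)$. Take $I$ and $f$ from Theorem \ref{tight}, and put $J=IT_\C$. In every field $b_j$ is a multiple of $b_j^2$. So membership holds in every closed fibre, and $f\in J^{*\C}$.

Suppose that $f\in J^{*\Q}$. By persistence, there is a finitely generated $A$-subalgebra $A'\subseteq\C$ such that $f\in(IT_{A'\otimes\Q})^{*\Q}$. After inverting an element, we may assume that $A'$ is smooth over $A$. For all large $p$, the ring $A'/pA'$ is non-zero and $f\in(IT_{A'/pA'})^*$.

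Let $D$ be one of the regular domains whose product is $A'/pA'$. It is flat over $\F_p[a]$. A maximal ideal of $D$ has finite residue field, and so contains a non-zero element of $\F_p[a]$. Thus some $b_j$ is a non-zero non-unit in $D$, and $b_j\notin b_j^2D$. This contradicts Theorem \ref{tight}.

(ii) Apply Theorem \ref{tight} with $A=\Z[a]$, $\fa_j=(a^j)$ and $b_j=1$, and put $J=IC$. For every $p$, we have $f\in(IT_D)^*$ when $D=\F_p[a,1/a]$. When $D=\F_p[a]$, we have $a^if\notin(IT_D)^*$ for all $i$. Hence $f\in(JC[1/a])^{*\Q}$, while no $a^if$ belongs to $J^{*\Q}$.
\end{proof}

Our last application contrasts with the uniform bounds for parameter ideals that follow from the Hartshorne--Speiser--Lyubeznik Theorem.

\begin{cor}\label{fte}
\begin{enumerate}
\item[(i)] For each $p$, no algorithm decides membership in the Frobenius closures of ideals of $T'_{\F_p}$. In this ring, $Q(I)$ is not bounded by any computable function of the degrees of a set of generators of $I$.
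\item[(ii)] There is a single ideal $I$ of $T'$ such that $Q(IT'_{\F_p})$ is not bounded by any computable function of $p$.
\end{enumerate}
\end{cor}

\begin{proof}
Given an upper bound for $Q(I)$, one can decide whether $f\in I^F$ by one ideal membership test.

For (i), start with a Turing machine, and let $A=\Z$ and $\fa_j=0$. Put $b_j=1$ if the machine halts within $j$ steps, and $b_j=0$ otherwise. Theorem \ref{frob} computes $I'$ and $f'$ such that $f'\in(I'T'_{\F_p})^F$ exactly when the machine halts. For (ii), apply Theorem \ref{loci} to a set of primes that is recursively enumerable but not recursive.
\end{proof}

Our rings have dimension $11$, whereas the fibres in \cite{BK} and \cite{BM} are graded of dimension two. The methods of this paper do not settle the following.

\begin{qu}
What is the least fibre dimension in which every enumerable set occurs in Theorem \ref{loci}? Which sets occur for homogeneous ideals in families of two-dimensional standard graded rings?
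\end{qu}

\begin{thebibliography}{99}

\bibitem{Br} H. Brenner, Bounds for test exponents, {\em Compos. Math.} 142 (2006) 451--463.

\bibitem{BK} H. Brenner and M. Katzman, On the arithmetic of tight closure, {\em J. Amer. Math. Soc.} 19 (2006) 659--672; arXiv:math/0412033.

\bibitem{BM} H. Brenner and P. Monsky, Tight closure does not commute with localization, {\em Ann. of Math.} 171 (2010) 571--588.

\bibitem{DS} L. van den Dries and K. Schmidt, Bounds in the theory of polynomial rings over fields. A nonstandard approach, {\em Invent. Math.} 76 (1984) 77--91.

\bibitem{Gr} \L. Grabowski, On Turing dynamical systems and the Atiyah problem, {\em Invent. Math.} 198 (2014) 27--69.

\bibitem{HHHL} V. Halava, T. Harju, H. J. Hoogeboom and M. Latteux, Equality sets for recursively enumerable languages, {\em Theor. Inform. Appl.} 39 (2005) 661--675.

\bibitem{Hi} F. Hirzebruch, Hilbert modular surfaces, {\em Enseign. Math.} 19 (1973) 183--281.

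\bibitem{HH94} M. Hochster and C. Huneke, $F$-regularity, test elements, and smooth base change, {\em Trans. Amer. Math. Soc.} 346 (1994) 1--62.

\bibitem{HH99} M. Hochster and C. Huneke, {\em Tight closure in equal characteristic zero}, manuscript, 1999.

\bibitem{Ka} U. Karras, Deformations of cusp singularities, {\em Proc. Sympos. Pure Math.} 30, Part 1 (1977) 37--44.

\bibitem{KS} M. Katzman and R. Y. Sharp, Uniform behaviour of the Frobenius closures of ideals generated by regular sequences, {\em J. Algebra} 295 (2006) 231--246.

\bibitem{KT} T. Kawakami and T. Takamatsu, A cusp surface singularity is Frobenius liftable, arXiv:2608.00644.

\bibitem{Mo} C. Moore, Generalized shifts: unpredictability and undecidability in dynamical systems, {\em Nonlinearity} 4 (1991) 199--230.

\bibitem{Po} E. L. Post, A variant of a recursively unsolvable problem, {\em Bull. Amer. Math. Soc.} 52 (1946) 264--268.

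\bibitem{Se} A. Seidenberg, Constructions in algebra, {\em Trans. Amer. Math. Soc.} 197 (1974) 273--313.

\bibitem{SY} R. Y. Sharp and Y. Yoshino, Right and left modules over the Frobenius skew polynomial ring in the $F$-finite case, arXiv:1008.3763.

\end{thebibliography}

\end{document}
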